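# The centre of the quantum vertex algebra of a Hecke symmetry, and a Feigin–Frenkel theorem for $\mathfrak{gl}_{m|n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kožić attached an $h$-adic quantum vertex algebra to every skew-invertible Hecke symmetry and showed, under additional hypotheses, that its quantum determinant is central. We determine the whole centre, for every such symmetry and at every level. The main ingredient is a description of the invariant polynomials on arcs in $\mathfrak{gl}_{m|n}$, proved using local cohomology on the Hilbert scheme of points in the plane. This also proves, for all $m,n$, the Molev–Ragoucy conjecture on the centre of the affine vertex superalgebra of $\mathfrak{gl}_{m|n}$ at the critical level, and the Molev–Mukhin conjecture on its character.

## 1. Results

### 1.1. The algebra

We recall the construction of [K, §§2–3]. Put $q=e^h$, $\nu=q-q^{-1}$ and $\mathrm{Mat}_k=\operatorname{End}((\mathbb C^N)^{\otimes k})$, and let $\mathsf P$ be the flip. Let $R\in\mathrm{Mat}_2[[h]]$ be a skew-invertible Hecke symmetry. Thus $R$ satisfies the braid relation and $(R-q)(R+q^{-1})=0$, and
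$$\operatorname{tr}_2R_{12}\Psi_{23}=\mathsf P_{13}=\operatorname{tr}_2\Psi_{12}R_{23}$$
for some $\Psi\in \mathrm{Mat}_2[[h]]$. Its *birank* $(m|n)$ records the degrees of the numerator and denominator of the Hilbert series of its exterior algebra. Put $d=m-n$. In general $N\ne m+n$, and $R$ is not a deformation of a flip or super-flip.

Fix $a\in\mathbb C^\times$, a level $c\in\mathbb C$ and an integer $M>0$. Set
$$b(u)=\frac1{e^{2u/a}-1},\qquad \check R(u)=R+\nu b(u),\qquad R(u)=g(u)\,\mathsf P\check R(u).$$
Here $g$ is an invertible constant multiple of the series $g_0\in1+h\mathbb C((u))[[h]]$ determined by
$$\prod_{j=0}^{M-1}g_0(u+jah)=\frac{1-e^{-2u/a}q^{-2(M-1)}}{1-e^{-2u/a}q^{-2M}}.\tag{1.1}$$

The space $V=\mathcal V_c(R)$ is the topologically free $\mathbb C[[h]]$-algebra generated by the coefficients of an $N\times N$ matrix power series $T^+(u)$, subject to
$$R(u-v)T_1^+(u)T_2^+(v)=T_2^+(v)T_1^+(u)R(u-v).\tag{1.2}$$
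For $v=(v_1,\dots,v_k)$, write
$$T(v)=T_1^+(v_1)\cdots T_k^+(v_k),\qquad G(z)=R_{0k}(z-v_k)\cdots R_{01}(z-v_1).$$
By [K, Prop. 3.1, Thm. 3.4], there are an invertible matrix of operators $\Theta(z)=T^-(z+hc/2)$ and an $h$-adic quantum vertex algebra structure on $V$ with
$$\Theta_0(z)T(v)=G(z+hc)^{-1}T(v)G(z),\tag{1.3}$$
$$Y(T(v),z)=T(z+v)\big(\Theta_1(z+v_1)\cdots\Theta_k(z+v_k)\big)^{-1}.\tag{1.4}$$
The *centre* is
$$\mathfrak z(V)=\{w\in V: Y(w',z)w\in V[[z]]\text{ for all }w'\in V\}.$$

Let $C=\operatorname{tr}_2\Psi$, and let $\operatorname{Tr}_i=\operatorname{tr}_i(C_i\,\cdot)$ be the $R$-trace. Without a subscript, $\operatorname{Tr}$ is taken over all factors. Let $\mathcal P^{(k)}$ be the antisymmetrizing idempotent of the Hecke algebra, and put
$$E_k(u)=\operatorname{Tr}\,\mathcal P^{(k)}\,T\big(u,u+ah,\dots,u+(k-1)ah\big).$$
When $n=0$, the series $E_m(u)$ is the quantum determinant.

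### 1.2. The best previous results

- Kožić [K, Thm. 6.1] proved that the coefficients of $E_m(u)$ are central if $n=0$, $M=m$, and a certain matrix $\mathcal N_R$ is scalar. I know of no stronger result for general Hecke symmetries.
- The centre was determined for the Yang $R$-matrix in [JKMY], and for the standard trigonometric $R$-matrix of $\mathfrak{gl}_N$ in [KM]. Both papers use the integral form $T^+=1+O(h)$.
- For the standard super $R$-matrices, families of central elements at the critical level are constructed in [BK] and [JLZ].
- Molev and Ragoucy [MR] constructed central vectors in the affine vertex superalgebra of $\mathfrak{gl}_{m|n}$ at the critical level and conjectured that they generate the centre. Molev and Mukhin [MM] conjectured the corresponding character. Beyond the case $mn=0$ of Feigin and Frenkel, these conjectures were proved for $(1|1)$ in [MM], for $(2|1)$ in [AN], and for $(m|1)$ in [AFN]. To my knowledge they were open whenever $m,n\ge2$.

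### 1.3. New results

Let $\mathfrak g=\mathfrak{gl}_{m|n}$. Let $\mathcal O$ be the free supercommutative algebra on the entries of a generic arc $X(t)=\sum_{r\ge0}X_rt^r$ in $\mathfrak g$, graded by $\deg X_r=r+1$. The Lie superalgebra $\mathfrak g[t]$ acts on it by $\delta_\xi X=[\xi,X]$. Define
$$\operatorname{Ber}(1+sX(t))=\sum_k e_k(t)s^k,$$
and let $\Lambda_{m|n}\subset\mathcal O^{\mathfrak g[t]}$ be generated by the coefficients of the $e_k(t)$.

**Theorem A.** *Let $R$ be any skew-invertible Hecke symmetry, of birank $(m|n)$.*

1. *If $M=d$ and $c=ad$, then $\mathfrak z(V)$ is commutative and is topologically generated by the coefficients of the $E_k(u)$, $k\ge1$. The assignment $E_k\mapsto e_k$ gives $\mathfrak z(V)/h\mathfrak z(V)\cong\Lambda_{m|n}$. If also $n=0$, the centre is the completed polynomial algebra in the coefficients of $E_1,\dots,E_m$.*
2. *If $n=0$, $c\ne am$, and either $M=m$ or $c=0$, then $\mathfrak z(V)$ is the completed polynomial algebra in the coefficients of $E_m(u)$.*
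3. *If $m=0$ and $c=0$, then $V$ coincides with the algebra attached to $(-R^{-1},-a)$, of birank $(n|0)$, and part 2 applies.*
4. *In all other cases $\mathfrak z(V)=\mathbb C[[h]]\mathbf 1$.*

In particular, the hypothesis on $\mathcal N_R$ is unnecessary.

**Theorem B.** *For all $m,n$, we have $\mathcal O^{\mathfrak g[t]}=\Lambda_{m|n}$, and restriction to diagonal arcs is injective on this algebra. For $m\ge n$ its Hilbert series is*
$$\prod_{i=1}^{d}\prod_{r\ge0}\frac1{1-\mathfrak q^{i+r}}\ \sum_{\ell(\lambda)\le n}\mathfrak q^{(d+1)|\lambda|}s_\lambda(1,\mathfrak q,\mathfrak q^2,\dots)^2.\tag{1.5}$$
*This is the generating function of plane partitions $\pi$ with $\pi_{m+1,n+1}=0$.*

The Hilbert series statement is [MM, Conj. 3.2].

**Corollary C (the Molev–Ragoucy conjecture).** *For all $m,n$, the centre of the affine vertex superalgebra $V_{\rm cri}(\mathfrak{gl}_{m|n})$ is generated, as a differential algebra, by each of the families $\{s_{kk}\}$, $\{b_{kk}\}$, $\{h_{kk}\}$ of Segal–Sugawara vectors of [MR].*

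Section 2 proves Theorem B and Corollary C. Sections 3–5 prove Theorem A.

## 2. Invariants of arcs

Write $[\varphi]_r$ for the coefficient of $t^r$ in $\varphi$. Changing parity interchanges $m,n$ and inverts the Berezinian, so we may assume $m\ge n$.

We use the theorem of Raïs–Tauvel and Beilinson–Drinfeld [RT; F, Thm. 3.4.2]. It says that the invariants of arcs in a reductive Lie algebra are freely generated by the $t$-coefficients of the basic invariant polynomials. This settles $n=0$, so assume $n\ge1$.

### 2.1. Restriction to diagonal arcs

Write a diagonal arc as $\operatorname{diag}(x_1(t),\dots,x_m(t),y_1(t),\dots,y_n(t))$. Part (b) below is a form of the cancellation property of [MM].

**Lemma 2.1.** (a) *Restriction to diagonal arcs is injective on $\mathcal O^{\mathfrak g[t]}$.*

(b) *Let $f$ be the restriction of an invariant, and fix $i,j$. There are polynomials $\varphi_r$ on diagonal arcs, almost all zero, such that for every $\gamma(t)$ the derivative of $f$ along $\delta x_i=\delta y_j=\gamma$ equals $\sum_r\varphi_r\,[\gamma(x_i-y_j)]_r$.*

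*Proof.* Write an invariant as $\sum f_p$, according to the degree in the off-diagonal variables. Let $E_{kl}$ denote the matrix units. For $\xi=\gamma(t)E_{kl}$ with $k\neq l$, the part of $\delta_\xi$ that lowers this degree is
$$\pm\sum_r[\gamma(X_{kk}-X_{ll})]_r\,\partial/\partial X_{kl,r}.$$
It kills the lowest nonzero $f_p$. Taking $\gamma=t^s$ and using descending induction on $s$ gives $\partial f_p/\partial X_{kl,s}=0$ for all $s$. Hence $p=0$, which proves (a).

Invariance under diagonal matrices gives $f_1=0$. Take $\xi=\gamma E_{i,m+j}$. With a common sign, $\delta_\xi x_i=\delta_\xi y_j=\pm\gamma X_{m+j,i}$. In the part of the invariance equation that is linear in the off-diagonal variables, take the coefficient of $X_{m+j,i;0}$. This gives (b), with $\pm\varphi_r$ the coefficient of $X_{i,m+j;r}X_{m+j,i;0}$ in $f_2$. ∎

### 2.2. Moments

Fix a restricted invariant $f$. By the Raïs–Tauvel theorem for $\mathfrak{gl}_m\oplus\mathfrak{gl}_n$, it is a polynomial in the coefficients of
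$$P(z,t)=\prod_i(z-x_i(t)),\qquad Q(z,t)=\prod_j(z-y_j(t)).$$
Expand at $z=\infty$:
$$P/Q=S(z,t)+\sum_{l\ge0}\mu_l(t)z^{-l-1},\qquad \mu_l(t)=\sum_r\mu_{l,r}t^r,$$
where $S$ is a monic polynomial of degree $d$ in $z$. By division with remainder, the coefficients of $S,Q,\mu_0,\dots,\mu_{n-1}$ are polynomial coordinates on the space of pairs $(P,Q)$. The restriction of $\Lambda_{m|n}$ is generated by the coefficients of $S$ and of all the $\mu_l$.

Expand $f$ in monomials in the coefficients of $S$. Let $F$ be the part of one coefficient of this expansion that has degree $k$ in $\mu_0,\dots,\mu_{n-1}$. **It suffices to express $F$ as a polynomial in the $\mu_{l,r}$, $l,r\ge0$, with constant coefficients.**

Let $\mathcal A=\bigoplus\mathcal A_k$ be the polynomial ring on independent symbols $\mu_{l,r}$, $l,r\ge0$. Define a $\mathbb C[t]$-linear map $\mu:\mathbb C[z,t]\to\mathcal A[[t]]$ by $\mu(z^l)=\mu_l(t)$. Fix $K\ge\max(k,1)$ and put
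$$\mathcal W=\operatorname{span}\{z^it^r:i<n,\ r<K\},\qquad \mathcal Q=z^n+\mathcal W.$$
Restricting $Q$ to the affine space $\mathcal Q$, we regard $F$ as an element of the degree $k$ part $\mathcal B_k$ of
$$\mathcal B=\mathbb C[\mathcal Q][\mu_{l,r}:l<n]=\big(\mathbb C[\mathcal Q]\otimes\mathcal A\big)\big/\big([\mu(z^lQ)]_r:l,r\ge0\big).$$
For $W\in\mathcal W$, let $\partial_W$ be the derivative along $\delta Q=W$, with $S,\mu_0,\dots,\mu_{n-1}$ fixed.

**Lemma 2.2.** *There are $0\ne\Delta\in\mathbb C[\mathcal Q]$ and $\psi_{l,r}\in\mathbb C[\mathcal Q]\otimes\mathcal A_{k-1}$, almost all zero, such that in $\mathcal B$*
$$\Delta\,\partial_WF=\sum_{l,r}\psi_{l,r}\,[\mu(z^lW)]_r\qquad\text{for all }W\in\mathcal W.\tag{2.1}$$

*Proof.* Let $\mathbb K$ be an algebraic closure of the field generated over $\mathbb C(\mathcal Q)$ by the coefficients of $S$. Treat the coefficients $w_{i,r}$ of $W$ as indeterminates. In $\mathbb K[\mu_{l,r}\,(l<n),w_{i,r}]$, let $J$ be the ideal generated by all $[\mu(z^lW)]_r$. These generators have bidegree $(1,1)$ in $(\mu,w)$ and coefficients in $\mathbb C[\mathcal Q]$. Let $B$ be the quotient by $J$ and by all monomials of some degree larger than that of $\partial_Wf$.

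The maximal ideal of $B$ is nilpotent. Modulo this ideal $P=SQ$, and $S(z,0)Q(z,0)$ has simple roots. By Hensel's lemma, $P$ and $Q$ split over $B[[t]]$. Label the roots so that $x_j$ and $y_j$ have the same residue for $j\le n$.

By the definition of $J$, the series $W\sum_l\mu_lz^{-l-1}$ is a polynomial in $z$ over $B[[t]]$. Hence $\delta P=WP/Q$ is a polynomial of degree less than $m$. Together with $\delta Q=W$, it defines a first-order variation fixing $P/Q$. This variation is therefore $\partial_W$. By Hensel's lemma it lifts to the roots, and
$$\sum_i\frac{\delta x_i}{z-x_i}=\sum_j\frac{\delta y_j}{z-y_j}.$$
The polynomials $(z-x_j)(z-y_j)$ for $j\le n$, and $z-x_i$ for $i>n$, are pairwise comaximal. Uniqueness of partial fractions gives
$$\delta x_i=0\quad(i>n),\qquad \delta x_j=\delta y_j,\qquad (x_j-y_j)\,\delta y_j=0\quad(j\le n).$$
By Lemma 2.1(b), $\partial_Wf=0$ in $B$. Since $J$ is homogeneous, $\partial_Wf\in J$.

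Take the component of bidegree $(k,1)$. Apply a $\mathbb C(\mathcal Q)$-linear functional $\mathbb K\to\mathbb C(\mathcal Q)$ that extracts the chosen monomial in the coefficients of $S$. Clearing denominators gives (2.1). ∎

For $k=0$, the lemma, applied for all $K$, shows that $F$ is constant. Assume $k\ge1$.

### 2.3. The Hilbert scheme

Let $H$ be the Hilbert scheme of length $k$ subschemes $\xi\subset\operatorname{Spec}\mathbb C[z,t]$. Let $\mathcal T$ be the tautological bundle, with fibre $\mathcal O_\xi$, and put $\mathcal L=\det\mathcal T$. Let $L\subset H$ consist of the subschemes supported on the line $t=0$. We use the following standard facts.

**(H1)** $H$ is smooth of dimension $2k$ (Fogarty). The subschemes of length $j$ supported at a given point form an irreducible variety of dimension $j-1$ [Br]. Thus $L$ has pure dimension $k$. A general point of any component of $L$ is a union of graphs $\{z=y_j(t),\ t^{k_j}=0\}$ with distinct $y_j(0)$.

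**(H2)** The natural map $\bigwedge^k\mathbb C[z,t]\to\Gamma(H,\mathcal L)$ is an isomorphism, and $H^i(H,\mathcal L)=0$ for $i>0$. This is the sign-isotypic part of the theorem on the Procesi bundle in [Ha].

**(H3)** Under the action $(z,t)\mapsto(sz,s^{-1}t)$, the fixed points are the monomial ideals. They are indexed by partitions $\lambda$ of $k$, the quotient having basis $z^{i-1}t^{j-1}$, $(i,j)\in\lambda$. The tangent weights are plus and minus the hook lengths of $\lambda$. The set $L$ is the union of the attracting cells $L_\lambda\cong\mathbb A^k$ for $s\to0$, and these can be ordered so that initial unions are closed. See [BB; N].

Let $Z=\mathbb C[t_1,\dots,t_k]^{S_k}$, with elementary symmetric generators $\epsilon_1,\dots,\epsilon_k$, and let $\mathfrak m=(\epsilon_1,\dots,\epsilon_k)$. Put
$$D=H^k_{\mathfrak m}(Z)=\varinjlim_j Z/(\epsilon_1^j,\dots,\epsilon_k^j).$$
The characteristic polynomial of $t$ on $\mathcal T$ makes $H$ a scheme over $Z$. By (H1), the $\epsilon_i$ form a regular sequence along their zero set $L$. So the only nonzero local cohomology sheaf of $\mathcal L$ along $L$ is
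$$\mathcal G=\mathcal H^k_L(\mathcal L)=\mathcal L\otimes_ZD.$$
For every open $U'\subset H$ we have $\Gamma(U',\mathcal G)=H^k_{L\cap U'}(U',\mathcal L)$.

**Lemma 2.3.** *There is an isomorphism $\mathcal A_k\cong\Gamma(H,\mathcal G)$ with the following property. For $\psi\in\mathcal A_{k-1}$ and $r\geq0$, the map $\varphi\mapsto\psi\,[\mu(\varphi)]_r$ on $\mathbb C[z,t]$ is induced by an $\mathcal O_H$-linear map $\mathcal T\to\mathcal G$.*

*Proof.* Identify $\mathcal A_1$ with $\mathbb C[z,t^{\pm1}]/\mathbb C[z,t]$ by $[\mu(\varphi)]_r\leftrightarrow\varphi t^{-r-1}$. The Čech complex gives
$$\mathcal A_1^{\otimes k}\cong\operatorname{sgn}\otimes H^k_{(t_1,\dots,t_k)}\big(\mathbb C[z,t]^{\otimes k}\big)\cong\operatorname{sgn}\otimes\,\mathbb C[z,t]^{\otimes k}\otimes_ZD.$$
The sign comes from permuting the Čech cover. The second isomorphism holds because $\mathfrak m$ generates an ideal with radical $(t_1,\dots,t_k)$. Both are $S_k$-equivariant and $\mathbb C[z,t]^{\otimes k}$-linear.

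Taking coinvariants and using (H2),
$$\mathcal A_k\cong{\textstyle\bigwedge^k}\mathbb C[z,t]\otimes_ZD=H^k_{\mathfrak m}(\Gamma(H,\mathcal L))=\Gamma(H,\mathcal G).$$
By the linearity just noted, the map in the statement is a finite sum of maps $\varphi\mapsto(\varphi\varphi_1)\wedge\varphi_2\wedge\dots\wedge\varphi_k\otimes\delta$. Each is induced by a map $\mathcal T\to\mathcal G$. ∎

Let $U\subset H$ be the open set on which $1,z,\dots,z^{n-1}$ generate $\mathcal O_\xi$ over $\mathbb C[t]$. Equivalently, the ideal of $\xi$ contains a polynomial that is monic of degree $n$ in $z$.

**Lemma 2.4.** *The restriction $\Gamma(H,\mathcal G)\to\Gamma(U,\mathcal G)$ is surjective. Its target has a torus-equivariant filtration with quotients $H^k_{L_\lambda}(\mathcal L)$, $\ell(\lambda)\le n$.*

*Proof.* Since $U$ is open and torus-stable, it contains a cell whenever it contains the fixed point of that cell. Conversely, suppose that $\xi\in L\cap U$ is annihilated by a monic $Q$ of degree $n$. Since $s^nQ(s^{-1}z,st)\to z^n$ as $s\to0$, the limit ideal contains $z^n$. Therefore
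$$L\cap U=\bigcup_{\ell(\lambda)\le n}L_\lambda.$$

Let $\mathcal N_\lambda$ be the normal bundle of $L_\lambda$. The only nonzero local cohomology sheaf of $\mathcal L$ along $L_\lambda$ is in degree $k$. It has an exhaustive filtration with quotients
$$\mathcal L|_{L_\lambda}\otimes\det\mathcal N_\lambda\otimes\operatorname{Sym}^j\mathcal N_\lambda,\qquad j\ge0.\tag{2.2}$$
As $L_\lambda$ is affine, $H^i_{L_\lambda}(\mathcal L)=0$ for $i\ne k$.

The long exact sequences of local cohomology now give the asserted filtration. They also give $H^{k+1}_{L\setminus U}(H,\mathcal L)=0$, which implies surjectivity. ∎

### 2.4. Descent

Let $\mathcal X\subset\mathcal Q\times H$ be the scheme of pairs $(Q,\xi)$ with $Q|_\xi=0$. Since $K\ge k$, the Cayley–Hamilton theorem shows that $\mathcal W\otimes\mathcal O_U\to\mathcal T|_U$ is surjective. So the projection $p:\mathcal X\to U$ is a torsor under the kernel, a vector bundle of rank $nK-k$.

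Lemma 2.3 gives a $\mathbb C[\mathcal Q]$-linear map $\mathbb C[\mathcal Q]\otimes\mathcal A_k\to\Gamma(\mathcal X,p^*\mathcal G)$. It kills each $\psi[\mu(z^lQ)]_r$, because $Q$ vanishes in $p^*\mathcal T$. We obtain
$$\iota:\mathcal B_k\to\Gamma(\mathcal X,p^*\mathcal G).$$

**Lemma 2.5.** (a) *The map $\iota$ is injective.*

(b) *Every nonzero $\Delta\in\mathbb C[\mathcal Q]$ acts injectively on $p^*\mathcal G$.*

*Proof.* (a) As $\mathcal B_k$ is free over $\mathbb C[\mathcal Q]$, we may extend scalars to $\mathbb C(\mathcal Q)$. The generic curve $\Sigma=\{Q=0\}$ is smooth and affine, so the generic fibre of $\mathcal X$ is the affine scheme $\operatorname{Sym}^k\Sigma$. As in Lemma 2.3, $\iota$ becomes
$${\textstyle\bigwedge^k}\mathcal O(\Sigma)\otimes_ZD\longrightarrow\Gamma(\operatorname{Sym}^k\Sigma,\mathcal L)\otimes_ZD.$$
This map is an isomorphism even before tensoring with $D$. Indeed, near a given geometric divisor, choose a function $x$ that separates its points and is étale at each of them. Then $1\wedge x\wedge\dots\wedge x^{k-1}$ generates both sides.

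(b) The sheaf $p^*\mathcal G$ is a direct limit of Cohen–Macaulay sheaves with support $p^{-1}(L\cap U)$. It therefore suffices to show that every component of this support dominates $\mathcal Q$.

Such a component is the preimage of a component of $L\cap U$, and has dimension $k+(nK-k)=\dim\mathcal Q$. Choose a union of graphs $\xi$ in that component of $L\cap U$, as in (H1). There are at most $n$ graphs, since $\xi\in U$. Add constants $y_j$ to obtain $n$ polynomials with distinct values at $0$. Let $Q$ be $\prod_j(z-y_j(t))$ truncated modulo $t^K$.

Then $(Q,\xi)$ lies in our component. The curve $Q=0$ is smooth at its $n$ points on $t=0$, so only finitely many of its length $k$ subschemes are supported there. Thus the component has a nonempty finite fibre over $\mathcal Q$, and hence dominates $\mathcal Q$. ∎

**Proof of the equality in Theorem B.** Let $\sum w_{i,r}z^it^r$ be a local section of $\ker(\mathcal W\otimes\mathcal O_U\to\mathcal T)$. It defines a vector field $\theta$ along the fibres of $p$, which acts on $p^*\mathcal G$. We have
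$$\theta(\iota F)=\sum w_{i,r}\,\iota(\partial_{z^it^r}F).$$
By (2.1) and the linearity in Lemma 2.3, $\Delta\,\theta(\iota F)=0$. Lemma 2.5(b) gives $\theta(\iota F)=0$.

Locally on $U$, a section of $p^*\mathcal G$ is a polynomial in fibre coordinates with coefficients in $\mathcal G$. All partial derivatives of $\iota F$ vanish. Hence $\iota F=p^*s$ for a unique $s\in\Gamma(U,\mathcal G)$. The schemes $\mathcal X$ are nested as $K$ grows, so uniqueness shows that $s$ is independent of $K$.

By Lemma 2.4, $s$ extends to some $F'\in\mathcal A_k$. By Lemma 2.5(a), $F=F'$ in $\mathcal B_k$ for every $K$. Hence $F=F'$ identically. Together with Lemma 2.1(a), this proves $\mathcal O^{\mathfrak g[t]}=\Lambda_{m|n}$. ∎

### 2.5. The Hilbert series and Corollary C

By Lemma 2.5(a), an element of $\mathcal A_k$ vanishes as a function of $(P,Q)$ exactly when its restriction to $U$ vanishes. So $\Lambda_{m|n}$ is the tensor product of $\bigoplus_k\Gamma(U,\mathcal G)$ with the polynomial ring on the coefficients of $S$. The latter contributes the double product in (1.5).

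Put $\deg z=1$ and $\deg t=-1$. Since $\deg\mu_{l,r}=d+l+r+1$, the grading on $\mathcal A_k$ is the torus grading shifted by $dk$. The fibre of $\mathcal L$ at $\lambda$ has degree $\mathsf n(\lambda)-\mathsf n(\lambda')$, where $\mathsf n(\lambda)=\sum(i-1)\lambda_i$. By (H3) and (2.2), the cell $L_\lambda$ contributes
$$\mathfrak q^{dk+\mathsf n(\lambda)-\mathsf n(\lambda')}\prod_{x\in\lambda}\frac{\mathfrak q^{\operatorname{hook}(x)}}{(1-\mathfrak q^{\operatorname{hook}(x)})^2}=\mathfrak q^{(d+1)k}s_\lambda(1,\mathfrak q,\dots)^2.$$
This proves (1.5).

To count plane partitions, slice them diagonally as in [OR]. The slice $\lambda=(\pi_{d+1,1},\pi_{d+2,2},\dots)$ has at most $n$ parts exactly when $\pi_{m+1,n+1}=0$. Summing over the main diagonal $\kappa$, the plane partitions with this slice have generating function
$$\sum_\kappa s_\kappa(1,\mathfrak q,\dots)\,s_{\kappa/\lambda}(\mathfrak q,\dots,\mathfrak q^d)\,s_\lambda(\mathfrak q^{d+1},\mathfrak q^{d+2},\dots).$$
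By the skew Cauchy identity, this is the $\lambda$-term of (1.5). Theorem B is proved. ∎

**Proof of Corollary C.** For the PBW filtration, $\operatorname{gr}V_{\rm cri}(\mathfrak g)\cong\mathcal O$ as a $\mathfrak g[t]$-module. The symbol of a central vector is therefore in $\Lambda_{m|n}$.

By [MR] (see [MM, §1.1]), the vectors $b_{kk}$, $s_{kk}$ and $h_{kk}$ are central. Their symbols are the elementary, power-sum and complete invariants of $X_0$, respectively. By the Newton identities, the symbols of the derivatives of each family generate $\Lambda_{m|n}$. Induction on PBW degree finishes the proof. ∎

## 3. Central elements of $V$

Put $\sigma=R|_{h=0}$. **From now on, permutations act on tensor powers of $\mathbb C^N$ through $\sigma$.** Let $A_k\subset\mathrm{Mat}_k$ be the image of $\mathbb C[S_k]$.

We use the following facts from [GPS, §§2–3]; the second is due to Phùng Hô Hai [P]. They apply here because the field generated over $\mathbb Q$ by $q$ and the entries of $R,\Psi$ embeds in $\mathbb C$.

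**(R1)** The matrix $C$ is invertible over $\mathbb C[[h]]$, and $C_1C_2$ commutes with $R$. Moreover,
$$\operatorname{Tr}_2R=1,\qquad \operatorname{Tr}_2(R^{-1}Y_1R)=\operatorname{Tr}Y,\qquad \operatorname{tr}C=(1-q^{-2d})/\nu.$$
Consequently $\operatorname{Tr}_2R^{-1}=q^{-2d}$.

**(R2)** The block $\lambda$ of the Hecke algebra acts nontrivially exactly when $\lambda_{m+1}\le n$. The rank of an idempotent does not change modulo $h$. So, by super Schur–Weyl duality, $A_k$ is canonically the image of $\mathbb C[S_k]$ in $\operatorname{End}((\mathbb C^{m|n})^{\otimes k})$.

**(R3)** If $n=0$, then $\mathcal P^{(m)}$ has rank one.

Put $\tilde R=g\check R$ and
$$B(z)=\tilde R_{k-1,k}(z-v_k)\cdots\tilde R_{01}(z-v_1).$$
Moving the flips to the left gives, for any matrix $Y$ on $k$ factors,
$$G(z+hc)^{-1}Y_{1\dots k}G(z)=B(z+hc)^{-1}Y_{0\dots k-1}B(z).\tag{3.1}$$
Modulo $h$, this equals
$$\widehat Y:=B_0^{-1}Y_{0\dots k-1}B_0,\qquad B_0=\sigma_{k-1,k}\cdots\sigma_{01}.$$
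Set
$$\alpha=\frac ca-d,\qquad \beta=1-\frac c{aM},\qquad \eta(u)=4b(u)(1+b(u))=\frac{a^2}{u^2}+O(1).$$
Case 1 of Theorem A is the case $\alpha=\beta=0$.

**Lemma 3.1.** *Modulo $h^3$, the result of applying $\operatorname{Tr}_{1\dots k}$ to (3.1) is*
$$\operatorname{Tr}Y+h^2\sum_{i=1}^k\eta(z-v_i)\operatorname{Tr}_{1\dots k}\Big(\widehat Y\big(\alpha\,(0\,i)+\beta\big)\Big).\tag{3.2}$$
*If $\alpha=\beta=0$, it is exactly $\operatorname{Tr}Y$.*

*Proof.* We have $\check R(u)^{-1}=\rho(u)^{-1}(R^{-1}-\nu b(u))$, where $\rho=1-\nu^2b(1+b)$. Expanding and using (R1),
$$\operatorname{Tr}_2\big(\tilde R(u+hc)^{-1}Y_1\tilde R(u)\big)=\chi(u)\Big(\operatorname{Tr}Y+\nu\,b(u)b(u+hc)e^{2u/a}(q^{2\alpha}-1)\,Y\Big),$$
where $\chi(u)=g(u)/\big(g(u+hc)\rho(u+hc)\big)$. The coefficient of $Y$ in the bracket is $h^2\alpha\eta(u)+O(h^3)$.

Equation (1.1) gives $g_0=1-2hb/M+O(h^2)$. Since $b'=-\eta/(2a)$ and $\rho=1-h^2\eta+O(h^3)$, we obtain $\chi=1+h^2\beta\eta+O(h^3)$.

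Dividing (1.1) by its shift under $u\mapsto u+ah$ gives
$$g(u)=g(u+aMh)\rho(u+aMh).$$
Thus $\chi=1$ exactly when $\beta=0$.

This proves the lemma for $k=1$. In general, take the traces in the order $k,k-1,\dots,1$. At each step the correction of order $h^2$ is $\eta\operatorname{Tr}_2\big(\sigma Y_1\sigma(\alpha\sigma+\beta)\big)$. The correction at step $i$ gives the $i$-th summand of (3.2). ∎

The next argument follows the trace method of Reshetikhin and Semenov-Tian-Shansky, as used in [KM].

Consider a product $e=E_{k_1}(u_1)\cdots E_{k_r}(u_r)$. It equals $\operatorname{Tr}\mathcal PT(v)$, where $\mathcal P=\mathcal P^{(k_1)}\otimes\dots\otimes\mathcal P^{(k_r)}$ and $v$ is the concatenation of the strings $(u_j,u_j+ah,\dots,u_j+(k_j-1)ah)$.

Call a matrix $Y$ *triangular* if $\mathcal PY=\mathcal PY\mathcal P$, and put $Y^\flat=\mathcal PY\mathcal P$. The map $Y\mapsto Y^\flat$ is multiplicative on triangular matrices.

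The matrix $T(v)$ is triangular. Indeed, $\check R(-ah)=R-q$. So for adjacent positions $i,i+1$ in one string, (1.2) gives
$$(R_{i,i+1}-q)\,T(v)\,(R_{i,i+1}+q^{-1})=0.$$
Hence $\mathcal PT(v)$ annihilates the right ideal generated by these $R_{i,i+1}+q^{-1}$, and that ideal contains $1-\mathcal P$.

This argument applies to any solution of (1.2). By the Yang–Baxter equation it applies to $G(z)^{-1}$. Hence $G(z)$ is also triangular, being the inverse of a block triangular matrix over a commutative ring. Since $\mathcal P$ commutes with $C^{\otimes k}$, (1.3) gives
$$\Theta(z)e=\operatorname{Tr}_{1\dots k}\big((G(z+hc)^{-1})^\flat\,T(v)^\flat\,G(z)^\flat\big)=\operatorname{Tr}_{1\dots k}\big(G(z+hc)^{-1}T(v)^\flat G(z)\big).\tag{3.3}$$

**Proposition 3.2.** *The coefficients of the $E_k(u)$ commute with one another. The identity $\Theta(z)e=1\otimes e$ holds for all products $e$ in case 1 of Theorem A, and for all products of series $E_m$ in case 2.*

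*Proof.* For two strings $I,J$, relation (1.2) gives $\mathcal R\,T_IT_J=T_JT_I\,\mathcal R$, where $\mathcal R$ is the usual rectangular product of $R$-matrices [K, Prop. 3.3]. Grouping its factors by rows, and then by columns, shows as above that $\mathcal R$ is triangular. It is invertible, has scalar entries, and commutes with the tensor power of $C$. Applying $\flat$, conjugating by $\mathcal R^\flat$ and taking $\operatorname{Tr}$ proves commutativity.

Case 1 follows from (3.3) and Lemma 3.1.

In case 2 we may assume $M=m$, since $\Theta$ is independent of $M$ when $c=0$. For one string of length $m$ starting at $u$, (R3) gives $G(z)^\flat=\Gamma(z-u)\otimes\mathcal P^{(m)}$. Here $\Gamma$ is an invertible $N\times N$ matrix independent of $c$. By (3.3),
$$\Theta(z)E_m(0)=\Gamma(z+hc)^{-1}\Gamma(z)\,E_m(0).$$
The element $E_m(0)$ is nonzero modulo $h$, by Lemma 4.4 below, whose proof is independent of this proposition. Case 1, at $c=am$, therefore gives $\Gamma(z+amh)=\Gamma(z)$. Comparing successive powers of $h$ shows that $\Gamma$ is constant in $z$.

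For several strings, $G(z)^\flat$ is a product of such constant matrices. So (3.3) gives $\Theta(z)e=1\otimes e$ at every level. ∎

By (1.4), any $w$ with $\Theta(z)w=1\otimes w$ is central and satisfies $Y(w',0)w=w'w$. Thus the subalgebras named in cases 1 and 2 are central, and their product is the vertex algebra product.

## 4. The classical limit

Put $\bar V=V/hV$, graded by the degree in the entries of $T^+$. Let $\mathcal D_k$ be the span of the coefficient functionals on $\mathbb C[[v_1,\dots,v_k]]$. It is a module over this ring. For $w=\sum w_j\otimes\delta_j\in\mathrm{Mat}_k\otimes\mathcal D_k$, put
$$\langle w\rangle=\sum_j\delta_j\operatorname{Tr}\big(T(v)w_j\big)\in\bar V_k.$$
Let $S_k$ act on $\mathrm{Mat}_k\otimes\mathcal D_k$ by conjugation and by permuting the variables.

**Lemma 4.1 (flatness).** *The map $w\mapsto\langle w\rangle$ identifies $\bar V_k$ with the coinvariants $(\mathrm{Mat}_k\otimes\mathcal D_k)_{S_k}$.*

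*Proof.* Put $R_i=R_{i,i+1}$ and $b_i=b(v_i-v_{i+1})$. Let $F^{s_i}$ denote $F$ with $v_i,v_{i+1}$ interchanged. On $\mathrm{Mat}_k[[v,h]]$ define
$$\ell_iF=R_iF,\qquad \tau_iF=F^{s_i}R_i-\nu b_i(F-F^{s_i}).$$
The relations of degree $k$ are the coefficients of $(\ell_i-\tau_i)T(v)$.

Over the fraction field, the operators
$$\tilde s_iF=F^{s_i}\check R_{i,i+1}(v_i-v_{i+1})/(q+\nu b_i)$$
define a semilinear action of $S_k$, by the Yang–Baxter equation and unitarity. The operators $\tau_i=(q+\nu b_i)\tilde s_i-\nu b_i$ are the corresponding Demazure–Lusztig operators, so they satisfy the Hecke relations. They commute with all the $\ell_j$.

By transposition, the degree $k$ part of the completed free algebra is a bimodule over the Hecke algebra, and the relations span its commutator subspace. Over $\mathbb C[[h]]$ the Hecke algebra is a product of matrix algebras, so this subspace is a direct summand. The quotient is therefore already topologically free.

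Consequently $\bar V$ is defined by the reduced relations $\sigma_{i,i+1}T(v)=T(v)^{s_i}\sigma_{i,i+1}$. The claim follows from (R1). ∎

For $Y\in\mathrm{Mat}_k$ and $Y'\in\mathrm{Mat}_l$, define elements of $\mathrm{Mat}_{k+l}$ by
$$Y^{(1)}=Y\otimes1,\qquad Y'^{(2)}=\pi(Y'\otimes1)\pi^{-1},$$
where $\pi$ is the block permutation taking $i$ to $k+i$ for $i\le l$. When the first block is the single factor $0$, we have $Y'^{(2)}=\widehat{Y'}$.

**Lemma 4.2.** *The maps $Y\otimes Y'\mapsto Y^{(1)}Y'^{(2)}$ and $Y\otimes Y'\mapsto Y'^{(2)}Y^{(1)}$ are linear isomorphisms $\mathrm{Mat}_k\otimes\mathrm{Mat}_l\to\mathrm{Mat}_{k+l}$.*

*Proof.* Write $\pi=\Sigma\Pi$, where $\Pi$ is the ordinary block flip and
$$\Sigma=\prod_{j=1}^l(\sigma\mathsf P)_{k,k+j}\cdots(\sigma\mathsf P)_{1,k+j}.$$
Then $Y^{(1)}Y'^{(2)}\pi\Pi^{-1}=(Y\otimes1)\Sigma(1\otimes Y')$. Its transpose in the last $l$ factors is $(Y\otimes Y'^{\,t})\Sigma^t$.

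The matrix $\Sigma^t$ is a product of partial transposes of $\sigma\mathsf P$, and these are invertible by skew-invertibility. This proves the first assertion. The second follows by interchanging the blocks. ∎

**Lemma 4.3.** *If $w\in\mathrm{Mat}_k$ and $\widehat w$ commutes with $\sum_{i=1}^k(0\,i)$, then $w\in A_k$.*

*Proof.* Conjugate by $B_0$, relabel, and work on $2k$ factors. Then $w^{(1)}$ commutes with $\sum_{i\le k}(i,k+1)$ and with the permutations of the last $k$ factors. So it commutes with every $y_j=\sum_{i\le k}(i,k+j)$.

Let $D_j$ be the sum of $(i_1,k+1)\cdots(i_j,k+j)$ over distinct $i_1,\dots,i_j\le k$. We have the recursion, familiar from the higher Capelli identities,
$$D_j=D_{j-1}y_j-\sum_{l<j}(k+l,k+j)D_{j-1}.$$
Hence $w^{(1)}$ commutes with $D_k=\tau\sum_{\pi\in S_k}\pi^{(1)}(\pi^{-1})^{(2)}$, where $\tau$ interchanges the two blocks.

Now $\tau w^{(1)}\tau=w^{(2)}$ commutes with each $\pi^{(1)}$. By Lemma 4.2, the commutation relation therefore becomes
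$$\sum_\pi\pi\otimes w\pi^{-1}=\sum_\pi\pi w\otimes\pi^{-1}\quad\text{in }\mathrm{Mat}_k\otimes\mathrm{Mat}_k.$$
The algebra $A_k$ is a sum of blocks of the group algebra, so the tensor $\sum\pi\otimes\pi^{-1}\in A_k\otimes A_k$ is nondegenerate. Choose a functional $\phi$ on $\mathrm{Mat}_k$ with $\sum\phi(\pi^{-1})\pi=1$. Applying $1\otimes\phi$ gives $w=\sum\phi(w\pi^{-1})\pi\in A_k$. ∎

For $\theta=\sum\theta_j\otimes\delta_j\in\mathrm{Mat}_{k+1}\otimes\mathcal D_k$, on the factors $0,\dots,k$, put
$$\langle\!\langle\theta\rangle\!\rangle=\sum_j\delta_j\operatorname{Tr}_{1\dots k}\big(\widehat{T(v)}\,\theta_j\big)\in\mathrm{Mat}_1\otimes\bar V_k.$$
For $w\in A_k\otimes\mathcal D_k$ and $\theta\in A_{k+1}\otimes\mathcal D_k$, define $\langle w\rangle_{\rm st}$ and $\langle\!\langle\theta\rangle\!\rangle_{\rm st}$ by the same formulas on $\mathbb C^{m|n}$, using (R2). There the trace is the supertrace, and both $T(v)$ and $\widehat{T(v)}$ are replaced by $X_1(v_1)\cdots X_k(v_k)$, with subscripts indicating tensor factors.

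Let $\bar V^{\rm tr}$ be the subalgebra of $\bar V$ spanned by the $\langle w\rangle$ with $w\in A_k\otimes\mathcal D_k$, $k\ge0$.

**Lemma 4.4 (transfer).** *The rule $\langle w\rangle\mapsto\langle w\rangle_{\rm st}$ is an injective algebra homomorphism $\bar V^{\rm tr}\to\mathcal O$, taking $E_k(u)\bmod h$ to $e_k(u)$. For $\theta\in A_{k+1}\otimes\mathcal D_k$, we have $\langle\!\langle\theta\rangle\!\rangle=0$ if and only if $\langle\!\langle\theta\rangle\!\rangle_{\rm st}=0$.*

*Proof.* By Lemma 4.1, $\langle w\rangle=0$ exactly when the $S_k$-average of $w$ is zero.

By Lemma 4.2, any $\theta\in\mathrm{Mat}_{k+1}\otimes\mathcal D_k$ is uniquely of the form $\sum\widehat{w_{ij}}\,(E_{ij})_0$. By (R1), $\operatorname{Tr}_{1\dots k}\widehat Y=\operatorname{Tr}Y$. Hence $\langle\!\langle\theta\rangle\!\rangle=\sum E_{ij}\otimes\langle w_{ij}\rangle$, and
$$\langle\!\langle\theta\rangle\!\rangle=0\iff\text{the $S_k$-average of $\theta$ is zero}.\tag{4.1}$$

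The same two criteria hold in $\mathcal O$, because $\mathcal O$ is free supercommutative and the supertrace form is nondegenerate. The remaining assertions follow from the definitions. ∎

Fix a graded identification $V=\bar V[[h]]$ and write
$$\Theta(z)=\mathsf K+h\mathsf K_1(z)+\cdots.$$
By (3.1), $\mathsf K$ is independent of $z$. Acting through the factor $0$, it sends $T(v)$ to $\widehat{T(v)}$. It is invertible because $\Theta$ is.

Let $\operatorname{Sing}$ denote the part with negative powers of $z$, and put $\Omega(z)=(\operatorname{Sing}\mathsf K_1(z))\mathsf K^{-1}$. Then
$$\operatorname{Sing}\Theta(z)^{-1}=-h\,\mathsf K^{-1}\Omega(z)+O(h^2).\tag{4.2}$$

**Lemma 4.5.** *We have*
$$\Omega(z)\langle w\rangle=a\,\Big\langle\!\!\Big\langle\sum_i(z-v_i)^{-1}\big[(0\,i),\widehat w\big]\Big\rangle\!\!\Big\rangle.\tag{4.3}$$
*If $y\in\bar V$ and $\operatorname{Res}_z\Omega(z)y=0$, then $y\in\bar V^{\rm tr}$. If $\Omega(z)y=0$, its image in $\mathcal O$ lies in $\Lambda_{m|n}$.*

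*Proof.* Since $\nu b(u)=ah/u+h\cdot(\text{regular})+O(h^2)$, formula (3.1) gives
$$\Omega_0(z)\widehat{T(v)}=a\sum_i(z-v_i)^{-1}\big[\widehat{T(v)},(0\,i)\big].\tag{4.4}$$
The scalar $g$ cancels at this order.

We claim that $\operatorname{Tr}_{1\dots k}[\widehat Y,(0\,i)]=0$ for every $Y$. Conjugation by $S_k$ reduces this to $i=k$. That case follows from $\operatorname{Tr}_2(\sigma Y_1)=Y=\operatorname{Tr}_2(Y_1\sigma)$.

Multiply (4.4) on the right by $\widehat w$, take the trace, and use the claim for $Y=T(v)w$. This proves (4.3).

The operators preserve degree, so we may assume $y=\langle w\rangle$ with $w$ invariant under $S_k$. If the residue vanishes, (4.1) gives $[\sum_i(0\,i),\widehat w]=0$. Lemma 4.3 then gives $w\in A_k\otimes\mathcal D_k$.

If all of (4.3) vanishes, transfer this identity to $\mathcal O$ by Lemma 4.4. Multiply by $\xi(z)\in\mathfrak g[z]$ in the factor $0$ and apply $\operatorname{Res}_z\operatorname{str}_0$. This replaces $(z-v_i)^{-1}(0\,i)$ by $\xi_i(v_i)$, so the identity becomes $\delta_\xi\langle w\rangle_{\rm st}=0$. Theorem B now applies. ∎

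The matrix $T^+(z)$ is not invertible over $V$, so the next step needs an argument.

**Lemma 4.6.** *If $w\in\mathfrak z(V)$, then $\Theta(z)^{-1}w$ has no negative powers of $z$.*

*Proof.* We first show that $T^+(0)$ is injective on $\mathbb C^N\otimes\bar V$. Define $\partial:\bar V_k\to\bar V_{k-1}$ by
$$\partial T(v)=\sum_i\pi_i\big(T(v_1,\dots,v_{i-1},v_{i+1},\dots,v_k)\otimes1\big)\pi_i^{-1},$$
where $\pi_i$ maps $1,\dots,k-1$ increasingly onto $\{1,\dots,k\}\setminus\{i\}$. The right side satisfies the reduced relations of Lemma 4.1, so $\partial$ is well defined.

Put $\mathsf N=T^+(0)\mathsf K^{-1}$. Then $\mathsf N_0\widehat{T(v)}=T(0,v)$, on the factors $0,\dots,k$. In $\partial T(0,v)$, the term omitting the factor $0$ is $\widehat{T(v)}$, and the other terms sum to $\mathsf N_0\,\partial\widehat{T(v)}$. Since $\mathsf K$ is invertible, $[\partial,\mathsf N]=1$.

Suppose $\mathsf Ny=0$ with $y\ne0$. Choose $p$ with $\partial^py\ne0=\partial^{p+1}y$. Then $0=\partial^{p+1}\mathsf Ny=(p+1)\partial^py$, a contradiction. This proves injectivity.

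Now let $w$ be central. By (1.4), $T^+(z)\Theta(z)^{-1}w$ is regular in $z$. Hence so is $T^+(z)y(z)$, where $y(z)=\operatorname{Sing}\Theta(z)^{-1}w$. If $y(z)\ne0$, divide it by the largest possible power of $h$ and reduce modulo $h$. The result has a pole of finite order whose leading coefficient is killed by $T^+(0)$. This contradicts injectivity. ∎

## 5. Proof of Theorem A

If $hy$ is central, then so is $y$. Thus $\mathfrak z(V)/h\mathfrak z(V)$ embeds in $\bar V$. The proposed subalgebras are central by Section 3. By successive approximation, it suffices to show that every central element agrees modulo $h$ with an element of the proposed subalgebra.

**First order.** Let $w\in\mathfrak z(V)$. Lemma 4.6 and (4.2) give $\Omega(z)\bar w=0$. By Lemmas 4.4 and 4.5,
$$w=e+hy,$$
where $y\in V$ and $e$ is a polynomial over $\mathbb C$ in the coefficients of the $E_k(u)$. This proves case 1. For $n=0$, algebraic independence follows from Lemma 4.4 and the Raïs–Tauvel theorem.

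**Second order.** Assume $(\alpha,\beta)\ne(0,0)$, and work in a fixed degree $k$. Write $\bar e=\langle\omega\rangle$, where $\omega$ is a linear combination of terms $\mathcal P\otimes\delta$. Each $\delta$ equates the variables within each string and then extracts a coefficient.

Modulo $h$, the variables within a string coincide, so $T(v)^\flat=T(v)\mathcal P$. By (3.3) and Lemma 3.1,
$$\Theta(z)e=e+h^2\Xi(z)+O(h^3),\qquad \operatorname{Sing}\Xi(z)=a^2\Big\langle\!\!\Big\langle\sum_i(z-v_i)^{-2}\,\widehat\omega\,\big(\alpha(0\,i)+\beta\big)\Big\rangle\!\!\Big\rangle.$$
The coefficient of $h^2$ in Lemma 4.6 now gives
$$\operatorname{Sing}\Xi(z)+\Omega(z)\bar y=0.\tag{5.1}$$

The first term has no residue. Hence $\bar y\in\bar V^{\rm tr}$ by Lemma 4.5, and Lemma 4.4 transfers (5.1) to $\mathcal O$. Pair it with a diagonal $\xi(z)\in\mathfrak g[z]$, as in the proof of Lemma 4.5, and restrict to diagonal arcs. The second term vanishes because $[\xi,X]=0$. In the first term, the double pole produces $\xi'$.

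Let $f$ be the restriction of $\langle\omega\rangle_{\rm st}$ to diagonal arcs. We have shown that $f$ is killed by every variation
$$\delta X(t)=\Phi(\varphi(t))\,X(t),\qquad \Phi(\varphi)=\alpha\varphi+\beta(\operatorname{str}\varphi)\,1,\tag{5.2}$$
where $\varphi(t)=\xi'(t)$ is an arbitrary diagonal polynomial matrix.

**The trivial cases.** Suppose that the image of $\Phi$ contains a constant diagonal matrix with positive entries. Every nonconstant monomial is an eigenvector of the corresponding derivation, with positive eigenvalue. So $f$ is constant, and by Lemmas 2.1(a) and 4.4, $\bar w$ is a scalar. Such a matrix exists in each of the following situations.

- If $\alpha=0$, then $\beta\ne0$, and the image contains $1$.
- If $c(M-d)\ne0$, then $\Phi(1)=\frac ca\left(1-\frac dM\right)1\ne0$.
- If $\alpha\ne0$ and $mn>0$, the image contains every diagonal matrix of supertrace zero, including $\operatorname{diag}(n,\dots,n\,|\,m,\dots,m)$.

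These situations cover case 4. What remains is $\alpha\ne0$, $mn=0$ and $c(M-d)=0$. Since $M>0$, these are exactly cases 2 and 3.

**Case 2.** Here the image of $\Phi$ contains all traceless diagonal matrices. By (5.2), $f$ is invariant under multiplication by diagonal arcs of determinant one, since these form a connected group at each finite jet order. Thus
$$f(x_1,\dots,x_m)=f(x_1\cdots x_m,1,\dots,1),$$
first for invertible arcs and then identically. So $f$ is a polynomial in the coefficients of $e_m(t)$, which are algebraically independent. By Lemmas 2.1(a) and 4.4, $\bar w$ is the same polynomial in the coefficients of $E_m(u)$.

**Case 3.** The operator $-R^{-1}$ is a skew-invertible Hecke symmetry [GPS, §2]. Its birank is $(n|m)$, since the symmetric and exterior algebras are interchanged. Replacing $(R,a)$ by $(-R^{-1},-a)$ replaces $\check R(u)$ by $-\check R(u)$. When $c=0$, formulas (1.2)–(1.4) are unaffected by rescaling the $R$-matrix. The two algebras and their vertex operators therefore coincide, and case 2 applies. ∎
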